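\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\EHF}{\mathcal{E}_{\mathrm{HF}}}
\newcommand{\Ncr}{N_{\mathrm{cr}}}
\newcommand{\tK}{\widetilde K}
\newcommand{\tU}{\widetilde U}
\newcommand{\trho}{\widetilde\varrho}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title[Dynamical Collapse in Many-Body Quantum Mechanics]{Dynamical Collapse of White Dwarfs in\\ Many-Body Quantum Mechanics}
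\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove gravitational collapse in finite time for the linear Schr\"odinger equation of $N$ pseudo-relativistic fermions with Newtonian attraction, when $N$ is slightly larger than the Chandrasekhar number. No mean-field limit is taken and no symmetry is assumed. Newton's law is left unchanged unless almost all particles lie in a ball of radius $\eps$. We show that a state with energy below $-\mu<0$ and small total momentum contracts to this scale, with probability close to one, within a time of order $N^{4/3}/\mu$. This time does not depend on $\eps$. The result applies to Slater determinants with negative Hartree-Fock energy and small energy fluctuations. Below the Chandrasekhar number, the probability of collapse tends to zero with $\eps$.
\end{abstract}

\maketitle

\section{Introduction and Description of the Problem}

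The subject of this paper is the collapse of a cold star, viewed as a time-dependent problem in the quantum mechanics of finitely many particles. In units with $\hbar=c=1$, the standard model of a white dwarf or neutron star is the Hamiltonian
\[
H^{(N)}=K-U,\qquad K=\sum_{k=1}^N\omega_k,\quad \omega_k=\sqrt{p_k^2+m^2},\qquad U=\kappa\sum_{k<l}\frac1{|x_k-x_l|},
\]
acting on $\bigwedge^N L^2(\RR^3)$, with $m,\kappa>0$. As in \cite{FL2}, spin is ignored.

The static theory is well understood \cite{LT,LY1}. Let $\kappa_n$ be the largest coupling for which $U\le\sum_k|p_k|$ holds for $n$ fermions; it is positive by Kato's inequality. Lieb and Yau \cite{LY1} proved that
\begin{equation}\label{LY}
\lim_{n\to\infty}n^{2/3}\kappa_n=\tau_c:=\inf_{\rho\ge0,\ \int\rho=1}\ \frac{\frac34(6\pi^2)^{1/3}\int\rho^{4/3}}{\frac12\iint\rho(x)\rho(y)|x-y|^{-1}} .
\end{equation}
Thus $H^{(N)}$ ceases to be bounded below near the \emph{Chandrasekhar number} $\Ncr=(\tau_c/\kappa)^{3/2}$, as predicted in \cite{Ch}.

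Whether a heavier star actually collapses has been studied through approximations. Fr\"ohlich and Lenzmann \cite{FL1,FL2} proved blow-up for radial solutions of Hartree equations with negative energy. This was extended to Hartree-Fock type equations in \cite{HS,HLLS}, and the singularity was analyzed in \cite{LL}. For a fluid model, Chen and Lin \cite{CL} recently constructed collapsing stars slightly above the critical mass.

The closest earlier result on the many-body dynamics is due to Michelangeli and Schlein \cite{MS}. It concerns bosons with a cutoff that vanishes as $N\to\infty$. They show that the kinetic energy per particle diverges if $t$ approaches the blow-up time of a Hartree solution and, simultaneously, $N\to\infty$ fast enough. For fermions with regular interactions, the mean-field limit was obtained in \cite{BPS}. Such arguments follow the star to smaller scales only by increasing $N$. Here we keep $N$ fixed and follow the star to arbitrarily small scales.

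\subsection{Heuristic Discussion}
For $N\simeq\Ncr$, the kinetic and potential energies of a star of radius $\ell$ are both of order $N^{4/3}/\ell$. The virial $\sum x_k\cdot p_k$, measured from the center of the star, is of order $N^{4/3}$, whatever the radius. If the energy is below $-\mu$, the virial decreases at least at the rate $\mu$. So the star should not survive longer than a time of order $N^{4/3}/\mu$.

This reasoning neglects two effects. The contracting core may eject particles, whose virial is unbounded. It may also drift, and no symmetry of the wave function can pin it to the origin. We therefore localize the virial around a center which is itself a function of the particle positions. The main task is to show that this center moves much more slowly than light, also in the presence of very energetic ejecta.

\subsection{The Hamiltonian with Cutoff}
Since $H^{(N)}$ is unbounded below, something must be prescribed at short distances. We change it only on configurations that have already collapsed. For $\bx=(x_1,\dots,x_N)$, let
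\[
r_\alpha(\bx)=\text{the radius of the smallest closed ball containing at least $(1-\alpha)N$ of the $x_k$}.
\]
Fix a small $\theta>0$, put $\vartheta(t)=\min\{1,(2t-1)_+\}$, and define, for $\eps>0$,
\[
H_\eps=K-\Theta U,\qquad\Theta=\vartheta(r_\theta/\eps).
\]
The potential is exactly Newtonian unless a fraction $1-\theta$ of all particles lies in a ball of radius $\eps$. In particular, $H_\eps$ agrees with $H^{(N)}$ outside the \emph{collapse region}
\[
\Omega_\eps=\{\bx:\ r_{8\theta}(\bx)\le8\eps\}.
\]

\subsection{Sojourn Time and Conserved Quantities}
In a linear theory, the divergence of a norm could be caused by a tail of negligible probability. We measure collapse instead by the \emph{sojourn time} (see, e.g., \cite{La})
\[
\cD_\eps(T)=\int_0^Te^{itH_\eps}\,\one_{\Omega_\eps}\,e^{-itH_\eps}\,\dd t .
\]
This bounded self-adjoint operator is the time spent in $\Omega_\eps$ up to time $T$. For a normalized state $\psi$, we write $\PP_\psi(\cD_\eps(T)\in I)=\|\one_I(\cD_\eps(T))\psi\|^2$. A passage through $\Omega_\eps$ at the speed of light takes a time of order $\eps$. The total momentum $P=\sum_kp_k$ commutes with $H_\eps$ and $\cD_\eps(T)$.

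\subsection{Notation}
We set $L=N^{4/3}$ and $V_k=\kappa\sum_{l\ne k}|x_k-x_l|^{-1}$. Many-particle wave functions are always antisymmetric. We write $\re A=\frac12(A+A^*)$, and $\la A\ra$ for the quadratic form of $A$ in the vector under consideration. The symbols $C$ and $\lesssim$ refer to universal constants. The constants in $C_\theta$ and $\lesssim_\theta$ depend on $\theta$ only.

Two configurations are \emph{neighbors} if they differ in at most one point. The function $r_\alpha$ is $1$-Lipschitz in each point, and $r_{\alpha+\theta}(\bx')\le r_\alpha(\bx)$ for neighbors, once $\theta N\ge1$.

\section{Main Results}

There is a universal $\theta_0>0$ such that, for every $0<\theta\le\theta_0$, there are $\eta>0$ and $N_0$ for which the following theorems hold whenever
\begin{equation}\label{hyp}
N\ge N_0\qquad\text{and}\qquad\kappa N^{2/3}\le(1+\eta)\tau_c .
\end{equation}
The second condition says that $N\le(1+\eta)^{3/2}\Ncr$. We assume \eqref{hyp} throughout.

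\subsection{Initial-Value Problem}

\begin{theorem}[\textbf{Well-posedness}]\label{th1}
For every $\eps>0$, the operator $H_\eps$ is self-adjoint on the antisymmetric functions in $H^1(\RR^{3N})$, and $H_\eps\ge-C_\theta N^{4/3}/\eps$.
\end{theorem}

Stars below the Chandrasekhar number do not reach the collapse region.

\begin{theorem}[\textbf{No collapse for $N<\Ncr$}]\label{th2}
Let $\eta_1>0$ and $\kappa N^{2/3}\le(1-\eta_1)\tau_c$, with $N$ sufficiently large depending on $\eta_1$. Then, for every state $\psi$ and all $T,\delta>0$,
\[
\lim_{\eps\to0}\PP_\psi\big(\cD_\eps(T)>\delta\eps\big)=0 .
\]
\end{theorem}

\subsection{Collapse in Finite Time}

Our main result is an operator inequality. Below, $c_0$ is a universal constant.

\begin{theorem}[\textbf{Collapse of states with negative energy}]\label{th3}
For $\mu>0$, let $\Pi$ be the spectral projection onto $\{H_\eps+c_0|P|\le-\mu\}$, and put $T_*=C_\theta N^{4/3}/\mu$. Then, for all $\eps>0$ and $T\ge T_*$,
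\begin{equation}\label{main}
\Pi\ \le\ \frac{T_*}{T}\,\frac{\cD_\eps(T)}{\eps}+\Big(\frac{T_*}T\Big)^2N^{-8/3}.
\end{equation}
In particular, for every state $\psi$ and all $\eps,\delta>0$,
\begin{equation}\label{prob}
\PP_\psi\big(\cD_\eps(T_*)\le\delta\eps\big)\le2\|(1-\Pi)\psi\|^2+2\delta+2N^{-8/3}.
\end{equation}
\end{theorem}

\begin{remarks*}
1) The time $T_*$ does not depend on $\eps$. So, at fixed $N$, the star reaches every length scale before the same finite time, and it does so with probability close to one. No symmetry, regularity or decay of $\psi$ is required.

2) The theorem includes a statement on mass concentration, analogous to \cite[Theorem 4]{FL2}. The collapse involves the fraction $1-8\theta$ of all particles, and $\theta$ can be taken arbitrarily small if $N$ is close enough to $\Ncr$.

3) We prove nothing for $N$ far above $\Ncr$, where the star might split into several supercritical fragments. The number $\eta$ obtained below is small. We also do not know whether the term $c_0|P|$ can be dropped. It is negligible for a star at rest, as the next theorem shows.

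4) Several known ideas enter the proof. Localized virials for nonlocal kinetic energies were used in \cite{BHL}, and time-dependent localization radii in \cite{MRS}. Lemma \ref{slow} adapts a gauge argument of Banica \cite{Ba} to fermions. The last step, a decomposition in time and frequency, is familiar from control theory \cite{BZ}.
\end{remarks*}

Next, we consider the initial states of Hartree-Fock theory. For a Slater determinant $\Psi=\phi_1\wedge\dots\wedge\phi_N$, the expectation $\EHF=\la\Psi,H^{(N)}\Psi\ra$ is the Hartree-Fock energy of \cite{FL2}.

\begin{theorem}[\textbf{Collapse of Slater determinants}]\label{th4}
Let $\phi_1,\dots,\phi_N\in H^1(\RR^3)$ be orthonormal, with $\sum_k\la\phi_k,p\,\phi_k\ra=0$ and $\EHF<0$. Put $\Sigma^2=\sum_k\|\omega\phi_k\|^2$, and let $T_*$ correspond to $\mu=|\EHF|/2$. Then, for every $\delta>0$,
\begin{equation}\label{slater}
\limsup_{\eps\to0}\ \PP_\Psi\big(\cD_\eps(T_*)\le\delta\eps\big)\le2\delta+C\,\frac{N^{2/3}\Sigma^2}{\EHF^2}.
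\end{equation}
Moreover, fix $m$ and $\tau\in(\tau_c,(1+\eta)\tau_c]$, and let $\kappa=\tau N^{-2/3}$. For all large $N$ there are such determinants for which $T_*=O(1)$ and the last term in \eqref{slater} is $O(N^{-1/3})$.
\end{theorem}

Theorems \ref{th2} and \ref{th4} together show that the Chandrasekhar number is, to leading order, the threshold for collapse under the many-body dynamics.

\section{Proof of Main Results}

The one-particle facts (A1)--(A5) and Lemmas \ref{onebody} and \ref{gauge} are collected in Appendix A. Lemma \ref{exclusion} is proved in Appendix B. We take $\theta_0\le1/40$ and $\eta\le\theta/12$.

\subsection{Proof of Theorem \ref{th1}}
Call a configuration \emph{$s$-spread} if every open ball of radius $s$ contains fewer than $(1-\theta)N$ of its points.

\begin{lemma}\label{spread}
For $n\le N$ particles, $U\le(1+2\eta)K$ and $\|U\psi\|\le2\|K\psi\|$. If $\psi$ vanishes outside the $s$-spread configurations, then
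\begin{align}
\la U\ra&\le(1-\theta/3)\la K\ra+C_\theta Ls^{-1}\|\psi\|^2,\label{sp1}\\
\|U\psi\|&\le(1-\theta/4)\|K\psi\|+C_\theta Ls^{-1}\|\psi\|.\label{sp2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{LY} and \eqref{hyp}, we have $\kappa/\kappa_n\le\max\{\frac12,(1+2\eta)(n/N)^{2/3}\}$ for $2\le n\le N$, if $N_0$ is large. This gives the first claim. It also gives $\kappa/\kappa_n\le1-\theta/2$ for $n\le(1-\theta)N$.

For \eqref{sp1} we use sliding and geometric localization, as in \cite{CLY,Le}. Choose $g_1\in C_c^\infty(\{|x|<1\})$ with $0\le g_1\le1$ and $\int g_1^4\ge(1-\theta/8)\int g_1^2>0$, and let $g(x)=g_1((x-a)/s)$. For $S\subset\{1,\dots,n\}$, the function
\[
\psi_S=\prod_{k\in S}g(x_k)\prod_{k\notin S}\big(1-g(x_k)^2\big)^{1/2}\,\psi
\]
is antisymmetric in the variables from $S$. It vanishes unless $|S|<(1-\theta)N$. Applying $U\le(1-\theta/2)K$ in these variables and summing over $S$, we get
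\[
\kappa\sum_{k<l}\Big\la\frac{g(x_k)^2g(x_l)^2}{|x_k-x_l|}\Big\ra\le(1-\theta/2)\sum_k\big\la g(x_k)\omega_kg(x_k)\big\ra .
\]
Now integrate over $a$ and divide by $\int g^2$. The numerator on the left becomes at least $1-\theta/8-C_\theta|x_k-x_l|/s$. The operator on the right becomes a Fourier multiplier bounded by $\omega_k+C_\theta/s$. Since $\kappa N^2\lesssim L$, this proves \eqref{sp1}.

To obtain the norm bounds, expand $U^2$ as a sum over pairs of pairs. By (A5), the overlapping pairs contribute at most
\begin{equation}\label{overlap}
\sum_kV_k^2\le4\kappa^2N\sum_{k\ne l}\omega_k\omega_l\lesssim N^{-1/3}K^2 .
\end{equation}
Write the available form bound as $U\le\alpha K+\beta$, and let superscripts indicate omitted particles. Subconfigurations of spread configurations are spread. So we may apply the form bound first with $x_k,x_l$ frozen, and then to $\omega_j^{1/2}\psi$ with $x_j$ frozen. The disjoint pairs therefore contribute
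\[
\sum_{k<l}\Big\la\frac{\kappa\,U^{(k,l)}}{|x_k-x_l|}\Big\ra\le\alpha\sum_j\la\omega_jU^{(j)}\ra+\beta\la U\ra\le\la(\alpha K+\beta)^2\ra .
\]
Hence $\|U\psi\|\le(\alpha+CN^{-1/6})\|K\psi\|+\beta\|\psi\|$, which gives both norm bounds.
\end{proof}

Suppose that $\psi\in H^1$ vanishes where $r_\theta<s$, for some $s\ge0$. If $s\ge\eps$, then $\Theta\psi=\psi$. Otherwise, $\Theta\psi$ lives on $(\eps/2)$-spread configurations, and $\|[K,\Theta]\|\lesssim N/\eps$ by (A1). In both cases, \eqref{sp2} gives
\[
\|\Theta U\psi\|\le(1-\theta/4)\|K\psi\|+\frac{C_\theta L}{\max\{s,\eps\}}\|\psi\| .
\]
Taking $s=0$, we get self-adjointness from the Kato-Rellich theorem. We also obtain, for every $E\le0$,
\begin{equation}\label{ell}
\|(K-E)\psi\|\lesssim_\theta\|(H_\eps-E)\psi\|+\frac L{\max\{s,\eps\}}\|\psi\| .
\end{equation}
With $s=0$, this excludes spectrum below $-C_\theta L/\eps$. \hfill$\blacksquare$

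\subsection{Proof of Theorem \ref{th2}}
Now $\kappa/\kappa_n\le1-\eta_1/2$ for all $n\le N$. The preceding computation gives $\|U\psi\|\le(1-\eta_1/3)\|K\psi\|$. Let $\psi\in H^1$. Since $\|H_\eps e^{-itH_\eps}\psi\|$ is constant, $\|Ue^{-itH_\eps}\psi\|$ is bounded uniformly in $t$ and $\eps$. On $\Omega_\eps$ we have $U\gtrsim\kappa N^2/\eps$. Hence $\la\psi,\cD_\eps(T)\psi\ra=O(\eps^2)$, and Markov's inequality proves the claim for $\psi\in H^1$. The general case follows by density. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{th3}}
Fix $E\le0$ and $T\ge\eps$. We abbreviate $\Omega=\Omega_\eps$ and
\[
\|\phi\|_*^2=\|\phi\|^2+T^2\|(H_\eps-E)\phi\|^2 .
\]

\medskip\noindent\emph{Step 1: A-priori bounds.}
Write $\bx=(x,\by)$ with $x=x_1$, and define
\[
\varrho=\min\{\max\{r_\theta,\eps\},NT\},\qquad\trho(\by)=\inf_x\varrho(x,\by),\qquad\chi=1-\vartheta\big(r_{7\theta}/(8\eps)\big).
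\]

\begin{lemma}\label{apriori}
For every $\phi\in H^1$,
\begin{gather}
\|\varrho K\phi\|+\|\varrho U\phi\|+|E|\|\varrho\phi\|+N^{1/2}\big(\|\varrho\omega_1\phi\|+\|\varrho p_1\phi\|\big)\lesssim_\theta L\|\phi\|_*,\label{ap1}\\
N\la\phi,\trho\,\omega_1\phi\ra\lesssim_\theta L\|\phi\|_*^2,\qquad
\la\chi\phi,K\chi\phi\ra\lesssim_\theta T^{-1}\|\phi\|_*^2+L\eps^{-1}\|\one_\Omega\phi\|^2 .\label{ap2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\sum_i\varphi_i(\varrho)^2=1$, where $\varphi_i$ is supported in $[2^i,2^{i+2}]$ and $|\varphi_i'|\lesssim2^{-i}$. For any choice of signs, $\sum_i\pm2^i\varphi_i(\varrho)$ is $C$-Lipschitz in each point. Averaging (A1) over the signs gives $\sum_i4^i\|[K,\varphi_i]\phi\|^2\lesssim N^2\|\phi\|^2$.

Apply \eqref{ell} to $\varphi_i\phi$, with $s=2^i$ if $2^i>\eps$ and with $s=0$ otherwise. Multiply by $2^i\le NT$, square and sum. We get $\|\varrho(K-E)\phi\|\lesssim_\theta L\|\phi\|_*$. By (A1), the same bound holds for $\|(K-E)\varrho\phi\|$. Then \eqref{ap1} follows from Lemma \ref{spread}, (A1) and $K^2\ge\sum\omega_k^2$.

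The function $\varrho-\trho$ is nonnegative and $1$-Lipschitz in $x$. So (A4) gives $\trho\,\omega_1\le\re(\varrho\omega_1)+C$, which implies the first bound in \eqref{ap2}. All neighbors of the support of $\chi$ belong to $\Omega$, and therefore $\|[K,\chi]\phi\|\lesssim N\eps^{-1}\|\one_\Omega\phi\|$. The second bound now follows from \eqref{ell}, applied to $\chi\phi$.
\end{proof}

\noindent\emph{Step 2: Center and radius of the core.}
The quantile function of a finite list of reals is $Q(t)=\inf\{r:\text{a fraction at least $t$ of the list is}\le r\}$. If one of $n$ entries is changed by $h$, then $Q$ changes by $|h|/n$ in $L^1(0,1)$.

For a configuration of $N$ or $N-1$ points, let $Q_i$ be the quantile function of the $i$-th coordinates. We define the center $X\in\RR^3$ by
\[
X^i=3\int_{1/3}^{2/3}Q_i(t)\,\dd t .
\]
It is symmetric and commutes with translations. Moreover:
\begin{itemize}
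\item[(X1)] Moving one point by $h$ changes $X$ by at most $4|h|/N$.
\item[(X2)] If the ball $B(a,s)$ contains at least $3N/4$ points, then $|X-a|\le2s$, and moving or deleting one point changes $X$ by at most $Cs/N$.
\end{itemize}
Indeed, in (X2) we have $|Q_i-a^i|\le s$ on $(\frac14,\frac34)$, and the new quantile function lies between $Q_i(t-2/N)$ and $Q_i(t+2/N)$. By (X1) and (A1), the velocity $\dot X=i[K,X]$ is bounded by a universal constant.

For a configuration $\by$ of $N-1$ points, let $Q$ be the quantile function of the $(N-1)^2$ distances $|y_k-y_l|$. We define the radius
\[
\ell(\by)=\frac1\theta\int_{1-6\theta}^{1-5\theta}Q(t)\,\dd t .
\]
Counting pairs, we find:
\begin{itemize}
\item[(L1)] Moving one point by $h$ changes $\ell$ by at most $C_\theta|h|/N$.
\item[(L2)] Some ball of radius $\ell$ contains at least $(1-7\theta)N$ points.
\item[(L3)] If a ball of radius $s$ contains at least $(1-2\theta)N-2$ points, then $\ell\le2s$.
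\end{itemize}

\medskip\noindent\emph{Step 3: The core moves slowly.}
Let $\tK$ and $\tU$ be the kinetic and potential energies of $N-1$ particles, and put $W=(1-\eta)\tK-\tU$.

\begin{lemma}\label{slow}
If $\eta$ is small enough, there is $M_\theta>0$ with the following property. Let $\psi\in H^{1/2}$ be a function of $N-1$ particles supported in $\{|X-a|\le s\le\ell\le4s\}$. Then
\[
|\la\dot X^i\ra|\le C\theta\|\psi\|^2+M_\theta\,\frac sL\,\la W\ra,\qquad i=1,2,3 .
\]
\end{lemma}

\begin{proof}
Let $\|\psi\|=1$. By (L2) and (X2), at most $7\theta N$ points lie outside $D=B(a,13s)$. Put $\Lambda=(\theta N)^{1/3}/s$. The Pauli principle gives $\sum_l\|\one(|p_l|\le\Lambda)\one_D(y_l)\psi\|^2\lesssim\Lambda^3|D|$. Hence
\[
\sum_l\|\one(|p_l|\le\Lambda)\psi\|^2\lesssim\theta N .
\]
Let $\xi=\theta^{7/3}L/(4s)$ and $F=\pm\xi X^i$. By (X1), $F$ is Lipschitz in each point with constant $q=4\xi/N=\theta^2\Lambda$. Lemma \ref{gauge} therefore yields
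\[
\la e^{-iF}\tK e^{iF}\ra\le\la\tK\ra\pm\xi\la\dot X^i\ra+C\theta\xi .
\]
The function $e^{iF}\psi$ is antisymmetric, and $(1+2\eta)\tK-\tU=W+3\eta\tK$ is nonnegative by Lemma \ref{spread}. Consequently,
\[
\xi|\la\dot X^i\ra|\le\la W\ra+3\eta\la\tK\ra+C\theta\xi .
\]
By (L3), $\psi$ lives on $(s/2)$-spread configurations. So \eqref{sp1} gives $\frac\theta4\la\tK\ra\le\la W\ra+C_\theta L/s$, with $C_\theta$ independent of $\eta$. We conclude that
\[
|\la\dot X^i\ra|\le\xi^{-1}(1+12\eta/\theta)\la W\ra+C\theta+C_\theta\eta,
\]
and we fix $\eta$ so that $C_\theta\eta\le\theta$.
\end{proof}

\noindent\emph{Step 4: The virial inequality.}
For $0<R\le T$ and $a\in\RR^3$, we introduce
\[
w(z)=\frac{|z|}{R+|z|},\qquad\gamma(z)=w(z)z,
\]
and the one-particle operators
\[
\cG_a=\re\big(\gamma(x-a)\cdot p\big),\qquad\cY_a=\omega^{1/2}w(x-a)\omega^{1/2}+\frac1R .
\]
The matrix $\nabla\gamma$ is symmetric, and $w\le\nabla\gamma\le2w$.

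Let $X^{(k)}$ be the center of the configuration with $x_k$ deleted, and put $z_k=x_k-X^{(k)}$ and $w_k=w(z_k)$. Let $G_k$ and $Y_k$ denote $\cG_a$ and $\cY_a$ acting on $x_k$, with $a=X^{(k)}$. Put $Y=\sum_kY_k$. Our localized virial is
\[
B=\sum_k\re(b_k\cdot p_k),\qquad b_k=x_k-X(\bx)-\gamma(z_k).
\]
By $\la i[H_\eps,B]\ra$ we mean $-2\im\la H_\eps\phi,B\phi\ra$.

\begin{lemma}\label{virial}
Let $\phi\in H^1$ vanish where $r_{2\theta}>NT$, and put $\Gamma=LR^{-1}\|\phi\|_*^2+L\eps^{-1}\|\one_\Omega\phi\|^2$. Then
\begin{gather}
|\la B\ra|+R|\la\partial_RB\ra|\le CR\la Y\ra+C_\theta L\|\phi\|_*^2,\label{vir0}\\
\la i[H_\eps,B]\ra\le E\|\phi\|^2+c_0\|\phi\|\|P\phi\|-\tfrac12\la Y\ra+C_\theta\Gamma .\label{vir}
\end{gather}
\end{lemma}

\begin{proof}
On the support of $\phi$ we have $r_{2\theta}\le\varrho$. Hence (X2) gives
\begin{equation}\label{bk}
b_k=\big(z_k-\gamma(z_k)\big)+O(\varrho/N),\qquad|b_k|\lesssim T .
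\end{equation}
So \eqref{vir0} follows from Lemma \ref{onebody}(i) and \eqref{ap1}. We prove \eqref{vir} in three parts. The commutator identities are computed on smooth functions supported away from the diagonals, and they extend to $\phi$ by continuity in $H^1$.

\smallskip\noindent\emph{(a) The commutator.}
We have $B=\sum\re(x_k\cdot p_k)-\re(X\cdot P)-\sum G_k$. The commutators of $iK$ with the first two terms are $K-\sum m^2/\omega_k$ and $-\dot X\cdot P$. By Lemma \ref{onebody}(ii), $i[\omega_k,G_k]\ge Y_k-m^2/\omega_k-C/R$. The mass terms cancel, and by antisymmetry
\[
\la i[K,B]\ra\le\la K\ra+c_0\|\phi\|\|P\phi\|-\la Y\ra+CNR^{-1}\|\phi\|^2+N|\la i[\tK,G_1]\ra| .
\]

The potential contributes $i[-\Theta U,B]=b\cdot\nabla(\Theta U)$. By (X1), $|z_k-z_l|\le2|x_k-x_l|$. Thus $|\gamma(z_k)-\gamma(z_l)|\le4\max\{w_k,w_l\}|x_k-x_l|$, which gives
\[
b\cdot\nabla U\le-U+4\sum_kw_kV_k\qquad\text{and}\qquad|b_k-b_l|\le5|x_k-x_l| .
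\]
Under the displacement $\bx\mapsto\bx+tb$, the points of an optimal ball therefore move by at most $10|t|r_\theta$, up to a common translation. Hence $|b\cdot\nabla r_\theta|\le10r_\theta$ almost everywhere, and $|b\cdot\nabla\Theta|\lesssim\one(r_\theta\le\eps)\le\chi^2$. By Lemma \ref{spread} and \eqref{ap2}, $\la\chi^2U\ra\lesssim_\theta\Gamma$. Since $\la H_\eps\ra\le E\|\phi\|^2+\Gamma$, we arrive at
\begin{equation}\label{a}
\la i[H_\eps,B]\ra\le E\|\phi\|^2+c_0\|\phi\|\|P\phi\|-\la Y\ra+4\sum_k\la w_kV_k\ra+N|\la i[\tK,G_1]\ra|+C_\theta\Gamma .
\end{equation}

\smallskip\noindent\emph{(b) The potential error.}
Fix a configuration and a ball of radius $r=r_{2\theta}\le\varrho$ containing at least $(1-2\theta)N$ points. Let $O$ be the set of indices of the points outside this ball. By (X2), $|z_l|\le3r$ for $l\notin O$.

In the sum $\kappa\sum_{k\ne l}w_k/|x_k-x_l|$, the terms with $|z_k|\le6r$ add up to at most $12\varrho U/R$. Those with $|x_k-x_l|\ge|z_k|/4$ add up to at most $CL/R$. In the remaining terms, $|z_l|>|z_k|/2>3r$. So $k,l\in O$ and $w_k\le2w_l$.

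Let $d_k$ be the distance from $x_k$ to the nearest other point. Smear each point uniformly over the ball of radius $d_k/2$. These balls are disjoint. Newton's theorem and the inequality $\iint\rho(x)\rho(y)|x-y|^{-1}\lesssim(\int\rho)^{2/3}\int\rho^{4/3}$ give
\[
\sum_{k\ne l\in S}|x_k-x_l|^{-1}\lesssim|S|^{2/3}\sum_{k\in S}d_k^{-1}
\]
for every set $S$. We take $S=\{k\in O:w_k>t\}$ and integrate over $t$. Since $|O|\le2\theta N$, the remaining terms add up to at most $C\theta^{2/3}\sum_kw_k/d_k$. By Lemma \ref{exclusion} and \eqref{ap1},
\begin{equation}\label{b}
\sum_k\la w_kV_k\ra\le C\theta^{2/3}\la Y\ra+C_\theta\Gamma .
\end{equation}

\smallskip\noindent\emph{(c) The drift of the center.}
In this part, $X$, $\dot X$ and $\ell$ refer to $\by$, while $\omega=\omega_1$ and $V=V_1$. We regard $\phi$ as a function of $\by$ with values in $L^2(\dd x)$, and define
\[
f(\by)^2=\la\phi(\by),\cY_{X(\by)}\phi(\by)\ra,\qquad g(\by)^2=\frac{\trho(\by)}R\|\omega^{1/2}\phi(\by)\|^2 .
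\]
Then $N\|f\|^2=\la Y\ra$, and $N\|g\|^2\lesssim_\theta\Gamma$ by \eqref{ap2}.

By (A2), the operator $\tK$ links neighbors $\by,\by'$ whose $l$-th points differ by $h$, with kernel $-J(h)$, for each of the $N-1$ values of $l$. We write $\Delta F=F(\by)-F(\by')$. Let $\overline\ell$ and $\underline\ell$ be the larger and the smaller of $\ell(\by)$ and $\ell(\by')$. If $\phi(\by)\ne0$, then (X1), (X2), (L2) and (L3) show that
\begin{equation}\label{nb}
\overline\ell\le2\trho(\by),\qquad|\Delta X|\lesssim N^{-1}\min\{|h|,\underline\ell\}.
\end{equation}

Choose a Whitney partition $\sum_{j\ge0}\chi_j(X,\ell)^2=1$ of the half-space, with $\sum_j|\nabla\chi_j|^2\lesssim\ell^{-2}$. We arrange that $\chi_0$ is supported in $\{\ell\le4\eps\}$, and that $\chi_j$, for $j\ge1$, is supported in a cell
\[
\{|X-a_j|\le s_j\le\ell\le4s_j\},\qquad s_j\ge2\eps .
\]
Put $\phi_j=\chi_j\phi$ and $\cY_j=\cY_{a_j}$. By (X1) and (L1), and with $k_s$ as in (A3),
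\begin{equation}\label{ims}
J(h)\,\overline\ell\sum_j|\Delta\chi_j|^2\lesssim_\theta\frac{\overline\ell}{|h|^4}\min\Big\{1,\frac{|h|^2}{(N\overline\ell)^2}\Big\}=\frac1Nk_{N\overline\ell}(h).
\end{equation}
Suppose that $a=X(\by')$, or that $a=a_j$ for a cell containing $\by$ or $\by'$. Then \eqref{nb} and Lemma \ref{onebody}(iii) give
\begin{equation}\label{cmp}
\la\phi(\by),\cY_a\phi(\by)\ra\le f(\by)^2+Cg(\by)^2 .
\end{equation}

The operator $i[\tK,G_1]$ has the principal-value kernel $iJ(\cG_{X(\by)}-\cG_{X(\by')})$, and $\dot X$ has the kernel $iJ\Delta X$. We make three replacements in the former.

First, we replace the difference by $\frac12(\nabla\cG_{X(\by)}+\nabla\cG_{X(\by')})\cdot\Delta X$. By Lemma \ref{onebody}(iii), the error is bounded as a form by $C|\Delta X|^2\omega/R$. By \eqref{nb}, $J|\Delta X|^2\lesssim N^{-2}\underline\ell\,k_{\underline\ell}$. So (A3) bounds the total error by $CN^{-1}\|g\|^2$. We are left with $\re\la\nabla\cG_X\phi,\dot X\phi\ra$.

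Second, we replace $\dot X$ by $\sum_j\chi_j\dot X\chi_j$. The difference has the kernel $\frac i2J\Delta X\sum_j|\Delta\chi_j|^2$. By Lemma \ref{onebody}(i), \eqref{nb}--\eqref{cmp} and (A3), the error is at most $C_\theta N^{-1}\|f+g\|^2$. The term $j=0$ is at most
\[
C\|\omega^{1/2}\chi_0\phi\|^2+CR^{-1}\|\phi\|^2\lesssim_\theta\Gamma/N .
\]
Here we have used that $\chi_0=\chi_0\chi$ by (L2), together with \eqref{ap2}.

Third, for $j\ge1$ we replace $\nabla\cG_X$ by $\nabla\cG_{a_j}$. By Lemma \ref{onebody}(iii) and the boundedness of $\dot X$, the error is at most $C\sum_js_jR^{-1}\|\omega^{1/2}\phi_j\|^2\lesssim\|g\|^2$.

In each cell we now have tensor products of operators in $x$ and in $\by$. If $\pm A_1\le D_1$ and $\pm A_2\le D_2$, then $\pm A_1\otimes A_2\le D_1\otimes D_2$; to see this, add the nonnegative products $(D_1-A_1)\otimes(D_2\pm A_2)$ and $(D_1+A_1)\otimes(D_2\mp A_2)$. Lemmas \ref{slow} and \ref{onebody}(i) and \eqref{cmp} therefore give
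\begin{equation}\label{c1}
N|\la i[\tK,G_1]\ra|\le\Big(C\theta+\frac{C_\theta}N\Big)\la Y\ra+C_\theta\Gamma+CM_\theta\frac NL\,S,
\end{equation}
where
\[
S=\sum_{j\ge1}s_j\la\phi_j,\cY_j\otimes W\,\phi_j\ra .
\]

It remains to bound $S$ from above. Moving one factor $\chi_j$ through $\tK$, we have
\[
\la\phi_j,\cY_j\otimes(\tK-\tU)\phi_j\ra=\re\la\cY_j\phi_j,\chi_j(\tK-\tU)\phi\ra+I_j,
\]
where $I_j$ is the form with kernel $\frac12J|\Delta\chi_j|^2\cY_j$. By \eqref{ims}, \eqref{cmp} and (A3), $\sum_js_j|I_j|\lesssim_\theta\|f+g\|^2$.

On the $j$-th cell, (L3) gives $r_\theta\ge\ell/2\ge\eps$ for every $x$. So $\Theta=1$ there, and
\[
\chi_j(\tK-\tU)\phi=\chi_j(H_\eps-E)\phi+E\phi_j+(V-\omega)\phi_j .
\]
The term with $E$ contributes a nonpositive amount to $S$. Recall that $\|\cY_j-w\omega\|\lesssim1/R$, where $w=w(x-a_j)$, and that $s_j\le2\trho$ wherever $\phi_j\ne0$. By \eqref{ap1}, the first term contributes at most
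\[
C\big(\|\varrho\omega\phi\|+NTR^{-1}\|\phi\|\big)\,T^{-1}\|\phi\|_*\lesssim_\theta\Gamma .
\]
In the last term, replacing $\cY_j$ by $w\omega$ costs at most $CR^{-1}\|\phi\|(\|\varrho U\phi\|+\|\varrho\omega\phi\|)\lesssim_\theta\Gamma$. Finally, we complete the square and use (A5) and Lemma \ref{onebody}(i):
\[
\re\la w\omega\phi_j,(V-\omega)\phi_j\ra\le\tfrac14\la\phi_j,wV^2\phi_j\ra\le C\kappa^2N\la\phi_j,\cY_j\otimes\tK\phi_j\ra .
\]
Since $\kappa^2N\lesssim N^{-1/3}$, this is absorbed by the term $-\eta\tK$ in $W$ when $N_0$ is large. Thus $S\le C_\theta(\|f+g\|^2+\Gamma)$, and \eqref{c1} becomes
\begin{equation}\label{c}
N|\la i[\tK,G_1]\ra|\le(C\theta+C_\theta/N)\la Y\ra+C_\theta\Gamma .
\end{equation}
We insert \eqref{b} and \eqref{c} into \eqref{a}. Choosing $\theta_0$ small and then $N_0$ large, we obtain \eqref{vir}.
\end{proof}

\noindent\emph{Step 5: Integration in time.}
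We claim that every $u\in H^1$ satisfies
\begin{equation}\label{obs}
|E|\|u\|^2\le c_0\|u\|\|Pu\|+\frac{C_\theta L}T\Big(\|u\|_*^2+\frac1\eps\la u,\cD_\eps(T)u\ra\Big).
\end{equation}
Let $u(t)=e^{-itH_\eps}u$. The norms $\|u(t)\|$, $\|Pu(t)\|$ and $\|u(t)\|_*$ are constant. Put
\[
\zeta=1-\vartheta\big(r_{2\theta}/(NT)\big),\qquad\phi(t)=\zeta u(t).
\]
Then $\phi$ is continuous in $H^1$ and $C^1$ in $L^2$, and $i\partial_t\phi=H_\eps\phi-[K,\zeta]u(t)$. The function $\zeta$ commutes with $P$, and $\|[K,\zeta]\|\lesssim1/T$. In particular, $\|\phi\|_*\lesssim\|u\|_*$.

Both $1-\zeta$ and $[K,\zeta]u(t)$ are supported in $Z=\{\varrho\ge NT/2\}$. By \eqref{bk} and \eqref{ap1},
\[
\|\one_ZB\phi\|\lesssim\frac1N\sum_k\|\varrho p_k\phi\|+N\|\phi\|\lesssim_\theta L\|u\|_*,\qquad|E|\|\one_Zu(t)\|\lesssim_\theta\frac LT\|u\|_* .
\]
Hence the source term changes $\frac{\dd}{\dd t}\la B\ra$ by at most $C_\theta LT^{-1}\|u\|_*^2$. The same bound holds for $|E|(\|u\|^2-\|\phi\|^2)$.

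We now let the localization radius depend on time:
\[
R(t)=c_1\,t(T-t)/T,\qquad0<t<T .
\]
Then $|\dot R|\le c_1$. If $c_1$ is a small universal constant, the terms $CR|\dot R|\la Y\ra$ coming from \eqref{vir0} are absorbed by the term $-\frac12R\la Y\ra$ coming from \eqref{vir}. So Lemma \ref{virial} gives
\[
\frac{\dd}{\dd t}\big(R\la\phi,B\phi\ra\big)\le R\big(E\|u\|^2+c_0\|u\|\|Pu\|\big)+C_\theta L\Big(\|u\|_*^2+\frac T\eps\|\one_\Omega u(t)\|^2\Big).
\]
The quantity $\la\phi,B\phi\ra$ is bounded on $(0,T)$, by \eqref{bk}, and $R$ vanishes at both endpoints. The left side therefore integrates to zero. Since $\int_0^TR\,\dd t=c_1T^2/6$, this proves \eqref{obs}.

\medskip\noindent\emph{Step 6: Spectral decomposition.}
Let $\mu T/L$ be large, depending on $\theta$. If $T<\eps$, then $\Pi=0$ by Theorem \ref{th1}. So let $T\ge\eps$. It suffices to work on each of the invariant subspaces $p_0-\mu/(4c_0)\le|P|<p_0$. On such a subspace, put $\widehat H=H_\eps+c_0p_0$.

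Fix $v\in C_c^\infty(0,1)$ such that $\hat v(\xi)=\int v(s)e^{-is\xi}\dd s$ has $L^2$-norm one. For a vector $\psi$ in the subspace, let
\[
u_\lambda=\hat v\big(T(\widehat H-\lambda)\big)\psi=\int v(s)\,e^{isT\lambda}e^{-isT\widehat H}\psi\,\dd s .
\]
Plancherel's theorem in $\lambda$ gives $T\int\la u_\lambda,\cD_\eps(T)u_\lambda\ra\dd\lambda\le\la\psi,\cD_\eps(2T)\psi\ra$. For $\lambda\le-\mu/2$, we apply \eqref{obs} with $E=\lambda-c_0p_0$ and get
\[
\|u_\lambda\|^2\le\beta\Big(\|u_\lambda\|^2+T^2\|(\widehat H-\lambda)u_\lambda\|^2+\frac1\eps\la u_\lambda,\cD_\eps(T)u_\lambda\ra\Big),\qquad\beta=\frac{2C_\theta L}{\mu T}.
\]
Let $\sigma$ be equal to $1$ on $(-\infty,-3\mu/4]$, equal to $0$ on $[-\mu/2,\infty)$, and affine in between. We multiply by $T\sigma(\lambda)^2$, integrate over $\lambda$, and use $|\sigma(\lambda-\xi/T)-\sigma(\lambda)|\le4|\xi|/(\mu T)$. The result is the operator inequality
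\[
\tfrac12\sigma(\widehat H)^2\le C\beta\,\sigma(\widehat H)^2+\beta\eps^{-1}\cD_\eps(2T)+C(\mu T)^{-2}.
\]
As $\beta$ is small, the first term on the right can be absorbed. Since $\Pi\le\sigma(\widehat H)^2$ on our subspace, \eqref{main} follows after renaming $2T$ and enlarging $C_\theta$.

Finally, let $\Pi'=\one(\cD_\eps(T_*)\le\delta\eps)$. By \eqref{main}, $\|\Pi'\Pi\|^2=\|\Pi'\Pi\Pi'\|\le\delta+N^{-8/3}$. Since $\|\Pi'\psi\|\le\|(1-\Pi)\psi\|+\|\Pi'\Pi\|$, we obtain \eqref{prob}. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{th4}}
In a Slater determinant, the variance of $\sum_kA_k$ is at most $\sum_k\|A\phi_k\|^2$. Thus the variance of $K$ is at most $\Sigma^2$, and $\|P\Psi\|\le\Sigma$. Moreover, $\|K\Psi\|\le N^{1/2}\Sigma$.

The correlation functions of $\Psi$ are determinants of positive semidefinite matrices. So Fischer's inequality gives $\rho^{(4)}\le\rho^{(2)}\otimes\rho^{(2)}$, and the disjoint pairs in $\la U^2\ra$ contribute at most $\la U\ra^2$. By \eqref{overlap}, the variance of $U$ is at most $CN^{2/3}\Sigma^2$. By dominated convergence, $H_\eps\Psi\to H^{(N)}\Psi$ as $\eps\to0$. Chebyshev's inequality now gives
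\[
\limsup_{\eps\to0}\|(1-\Pi)\Psi\|\le\frac2{|\EHF|}\Big(\|(H^{(N)}-\EHF)\Psi\|+c_0\|P\Psi\|\Big)\lesssim\frac{N^{1/3}\Sigma}{|\EHF|}.
\]
Since $|\EHF|\le3N^{1/2}\Sigma$, the term $N^{-8/3}$ in \eqref{prob} is of lower order, and \eqref{slater} follows.

Now let $\tau>\tau_c$. Choose a probability density $\rho=\sum_i\nu_i|Q_i|^{-1}\one_{Q_i}$, with finitely many disjoint cubes $Q_i$, for which the quotient in \eqref{LY} is smaller than $\tau$. As orbitals we take the lowest $\nu_iN+O(1)$ real Dirichlet eigenfunctions of each cube. Their mean momenta vanish. Weyl's law and $\la\phi_k,\omega\phi_k\ra\le\|\nabla\phi_k\|+m$ give
\[
\Sigma^2=O(N^{5/3}),\qquad\la K\ra\le L\Big(\tfrac34(6\pi^2)^{1/3}\int\rho^{4/3}+o(1)\Big).
\]
The normalized particle density converges weakly to $\rho$, and the direct energy is weakly lower semicontinuous. By Kato's inequality, the exchange energy is at most $C\kappa\la K\ra=o(L)$. Hence $\EHF\le-cL$ for some $c>0$ and all large $N$. This proves the last claim. \hfill$\blacksquare$

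\appendix
\section{One-Particle Estimates}

Here $\omega=\sqrt{p^2+m^2}$ acts on $L^2(\RR^3)$. All constants are independent of $m$.

\smallskip\noindent
(A1) The Calder\'on commutator estimate states that $\|[\omega,F]\|\lesssim\|\nabla F\|_\infty$ for Lipschitz $F$; see \cite[Ch.~VII, \S3.5]{St}. Uniformity in $m$ follows by scaling.

\smallskip\noindent
(A2) By \cite[Theorem 7.12]{LiL}, $\la f,\omega f\ra=m\|f\|^2+\frac12\iint J(x-x')|f(x)-f(x')|^2$, with $J(h)=m^2K_2(m|h|)/(2\pi^2|h|^2)$, where $K_2$ is the modified Bessel function. We have $0<J\le\pi^{-2}|h|^{-4}$ and $|\nabla J|\lesssim|h|^{-5}$. For $|p|$ in place of $\omega$, the kernel is $\pi^{-2}|h|^{-4}$.

\smallskip\noindent
(A3) Let $k_s(h)=|h|^{-4}\min\{s,|h|^2/s\}$. This function is radially decreasing, and its integral does not depend on $s>0$. For any measurable $s(x)$, the kernel $k_{s(x)}(x-x')$ is thus dominated by the Hardy-Littlewood maximal operator, and is bounded on $L^2$ by a universal constant. The same is true if $s$ is the maximum or the minimum of $s(x)$ and $s(x')$.

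\smallskip\noindent
(A4) If $g\ge0$ is Lipschitz with constant $q$, then $\|g^{1/2}\omega g^{1/2}-\re(g\omega)\|\lesssim q$. Indeed, the kernel of the difference is $\frac12J\,(g(x)^{1/2}-g(x')^{1/2})^2\lesssim q\,k_s$, with $s=\max\{g(x),g(x')\}/q$.

\smallskip\noindent
(A5) For two particles, $|x-y|^{-2}\le4\omega_x\omega_y$. Indeed, by Hardy's inequality, $|x-y|^{-1}\omega_x^{-z}\omega_y^{z-1}$ has norm at most $2$ for $\re z\in\{0,1\}$, and hence also for $z=1/2$.

\smallskip
Let $w$, $\gamma$, $\cG_a$ and $\cY_a$ be as in Step 4. We call a real function $F$ \emph{admissible} if $|\partial^\alpha F(z)|\lesssim w(z)|z|^{-|\alpha|}$ for $z\ne0$ and $|\alpha|\le5$. The function $w$ and the components of $\nabla\gamma$, of $(z-\gamma)/R=wz/|z|$ and of $\partial_R\gamma=-w^2z/|z|$ are admissible.

\begin{lemma}\label{onebody}
The following hold, with $w$ and $F$ evaluated at $x-a$.
\begin{itemize}
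\item[(i)] $\|\cY_a-w\omega\|\lesssim1/R$ and $w^{1/2}\omega w^{1/2}\lesssim\cY_a$. If $F$ is admissible, then $\pm\re(Fp_i)\lesssim\cY_a$. In particular, $\pm\nabla\cG_a\lesssim\cY_a$, where $\nabla$ is the gradient in $a$.
\item[(ii)] The form $i[\omega,\cG_a]$ is bounded on $H^{1/2}$, and $i[\omega,\cG_a]\ge\cY_a-m^2/\omega-C/R$.
\item[(iii)] $\pm(\cY_a-\cY_{a'})$ and $\pm(\nabla\cG_a-\nabla\cG_{a'})$ are bounded above by $C|a-a'|\omega/R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a=0$, and write $A\approx A'$ if $\|A-A'\|\lesssim1/R$. Split an admissible $F$ into smooth pieces $F_j$ supported in $|z|\sim2^j$. Then $|\hat F_j(\xi)|\lesssim R^{-1}2^{4j}(1+2^j|\xi|)^{-5}$, so $\sum_j|\hat F_j(\xi)|\lesssim R^{-1}|\xi|^{-4}$. The kernel $|p-q|^{-2}(|p|+|q|)^{-1}$ is bounded on $L^2(\RR^3)$, by Schur's test with the weight $|p|^{-3/2}$. Therefore an operator with Fourier kernel $\hat F(p-q)\sigma(p,q)$ is $\approx0$ whenever
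\begin{equation}\label{symb}
|\sigma(p,q)|\lesssim\frac{|p-q|^2}{\omega(p)+\omega(q)} .
\end{equation}

Put $\pi_0=m\omega^{-1/2}$ and $\pi_i=p_i\omega^{-1/2}$, so that $\sum_{\nu=0}^3\pi_\nu^2=\omega$. If $\pi$ and $\pi'$ are any of $\omega^{1/2},\pi_0,\dots,\pi_3$, then $\re(\pi F\pi')\approx\re(F\pi\pi')$. Indeed, the difference has $\sigma=-\frac12(\pi(p)-\pi(q))(\pi'(p)-\pi'(q))$, which obeys \eqref{symb}. In particular,
\[
\cY_0\approx\re(w\omega)\approx\sum_\nu\pi_\nu w\pi_\nu,\qquad\re(Fp_i)\approx\re(\omega^{1/2}F\pi_i).
\]
Now (i) follows from (A1), (A4), the Cauchy-Schwarz inequality and $\cY_0\ge1/R$.

The Fourier kernel of $i[\omega,\cG_0]$ is
\[
\sum_{i,j}\widehat{\partial_i\gamma_j}(p-q)\,\frac{(p+q)_i(p+q)_j}{2(\omega(p)+\omega(q))}.
\]
With $v(p)=p/\omega(p)$, it differs from the kernel of $\sum_{i,j}\re(\partial_i\gamma_j\,\pi_i\pi_j)$ by terms with
\[
\sigma=-\frac{\omega(p)\omega(q)}{2(\omega(p)+\omega(q))}\,\big(v(p)-v(q)\big)_i\big(v(p)-v(q)\big)_j ,
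\]
which again obeys \eqref{symb}. Hence
\[
i[\omega,\cG_0]\approx\sum_{i,j}\pi_i(\partial_i\gamma_j)\pi_j\ge\sum_{\nu=0}^3\pi_\nu w\pi_\nu-m^2/\omega,
\]
and (ii) follows.

The first bound in (iii) holds because $|\nabla w|\le1/R$. For the second, note that $|\nabla^2\gamma|\lesssim1/R$ and $|\nabla^3\gamma|\lesssim1/(R|z|)$. By Hardy's inequality, multiplication by $\nabla^2\gamma$ has norm at most $C/R$ on $L^2$ and on $\dot H^1$, and hence on $\dot H^{1/2}$. So $\pm\nabla^2\cG_a\lesssim|p|/R$.
\end{proof}

\begin{lemma}\label{gauge}
Let $F$ be real and Lipschitz with constant $q$, and let $\cR=e^{-iF}\omega e^{iF}-\omega-i[\omega,F]$. Then, for every $\Lambda>0$,
\[
|\la f,\cR f\ra|\lesssim q\Big(\sqrt{q/\Lambda}\,\|f\|^2+\|\one(|p|\le\Lambda)f\|^2\Big).
\]
\end{lemma}

\begin{proof}
By (A1), $\|\cR\|\lesssim q$. The kernel of $\cR$ is $J(h)(1-e^{-i\Delta F}-i\Delta F)$, where $h=x-x'$ and $\Delta F=F(x)-F(x')$. Split it smoothly at $|h|\sim d$. The near part is bounded pointwise by $Cq^2|h|^{-2}$, so its norm is at most $Cq^2d$. The $x'$-gradient of the far part is bounded by $Cq|h|^{-4}\one(|h|\ge d/2)$. So the far part, composed with $p_i$, has norm at most $Cq/d$. Therefore
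\[
\|\cR\,\one(|p|>\Lambda)\|\lesssim q^2d+\frac q{d\Lambda}.
\]
We choose $d=(q\Lambda)^{-1/2}$ and use that $\cR$ is self-adjoint.
\end{proof}

\section{Lower Bound for the Weighted Kinetic Energy}

The next estimate is a weighted version of a nearest-neighbor inequality of Lieb and Yau \cite{LY2}. The proof combines local exclusion \cite{DL} with the decomposition into balls from \cite{FdL}. We use the notation of Step 4.

\begin{lemma}\label{exclusion}
For antisymmetric $\phi\in H^{1/2}$, we have $\sum_k\la w_k/d_k\ra\lesssim\la Y\ra$.
\end{lemma}

\begin{proof}
Let $D=B(y,r)$, and let $n_D$ be the number of particles in $D$. Suppose that $x_k,x_l,a\in D$, with $k\ne l$. Displaying only the $k$-th and $l$-th variables, antisymmetry gives
\[
2\phi(x_k,x_l)=[\phi(x_k,x_l)-\phi(a,x_l)]+[\phi(a,x_l)-\phi(a,x_k)]+[\phi(a,x_k)-\phi(x_l,x_k)].
\]
Each bracket moves one particle within $D$ and preserves $n_D$. Put
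\[
\nu_k=w(y-X^{(k)})\,\one\big(|y-X^{(k)}|\ge10r\big).
\]
By (X1), the centers $X^{(k)}$ and $X^{(l)}$ of all configurations in the identity lie within distance $r$ of the original $X^{(k)}$. So, if $\nu_k\ne0$, the moving particle $j$ in each bracket satisfies $\nu_k\le2w_j$, and its displacement is at most $|z_j|/2$.

We square the identity and multiply by $\nu_k/(n_D-1)$. Then we average over $a\in D$, integrate over the configurations with $x_k,x_l\in D$, and sum over $k\ne l$. This gives
\begin{multline*}
\sum_k\big\la\nu_k\one_D(x_k)\one(n_D\ge2)\big\ra\\
\lesssim\sum_j\iint_{|h|\le|z_j|/2}\frac{\one_D(x_j)\one_D(x_j+h)}{|D|}\,w_j\,|\phi(\bx)-\phi(\bx+h_j)|^2\,\dd h\,\dd\bx,
\end{multline*}
where $\bx+h_j$ is the configuration with $x_j$ shifted by $h$.

Now integrate against $r^{-5}\dd y\,\dd r$. On the left we keep only the balls with $2d_k\le r\le|z_k|/11$ and $|y-x_k|\le r/2$. For these, $n_D\ge2$ and $\nu_k\ge w_k/2$. We obtain
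\[
\sum_k\Big\la w_k\Big(\frac1{2d_k}-\frac{11}{|z_k|}\Big)\Big\ra\lesssim\sum_j\iint_{|h|\le|z_j|/2}w_j\,\frac{|\phi(\bx)-\phi(\bx+h_j)|^2}{|h|^4}\,\dd h\,\dd\bx .
\]
For $|h|\le|z|/2$ we have $|w(z+h)^{1/2}-w(z)^{1/2}|^2\lesssim|h|^2/(R|z|)$. So, by (A2), the right side is at most $C\sum_j\la w_j^{1/2}|p_j|w_j^{1/2}+1/R\ra$. By Lemma \ref{onebody}(i), this is at most $C\la Y\ra$. Since $w_k/|z_k|\le1/R\le Y_k$, the lemma follows.
\end{proof}

\end{document}
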